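\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Finiteness of ribbon predecessors]{A 3-manifold with positive first Betti number has finitely many irreducible ribbon predecessors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that only finitely many irreducible 3-manifolds admit a ribbon rational homology cobordism to a given closed 3-manifold with positive first Betti number. In particular, every knot or link has finitely many predecessors under ribbon concordance, which for knots was conjectured by Baldwin and Sivek. For an arbitrary closed 3-manifold we prove that there are finitely many predecessors of bounded volume. The proofs use approximations of 3-manifold groups by finite $p$-groups, and the Chern--Simons function on unitary representation varieties.
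\end{abstract}

\maketitle

\section{Introduction}

Let $Y'$ and $Y$ be closed, connected, oriented 3-manifolds. A {\it ribbon rational homology cobordism} from $Y'$ to $Y$ is a smooth cobordism $W$, built from $Y'\times[0,1]$ with handles of index $1$ and $2$, such that $H_*(W,Y';\Q)=0$ \cite{DLVW}. If one exists we write $Y'\leq Y$ and call $Y'$ a {\it predecessor} of $Y$. The model is Gordon's relation on knots and links \cite{Gordon}: $J\leq K$ if there is a concordance in $S^3\times[0,1]$ from $J\times\{0\}$ to $K\times\{1\}$ with no local maxima.

Agol proved that this relation is a partial order on knots \cite{Agol22}; for 3-manifolds see \cite{FMZ,Huber,Ghanem}. Gordon asked whether every descending chain of knots stabilizes \cite[Question 6.2]{Gordon}, and Baldwin and Sivek proposed that a knot has only finitely many predecessors \cite{BS}, \cite[Conjecture 1.1]{BHS}. The results so far concern fibered knots. Every knot has finitely many hyperbolic fibered predecessors \cite{BS}, and in fact finitely many fibered predecessors \cite{BHS}. A fibered knot has finitely many predecessors \cite{AgolRen,BHS}. These papers also bound the volume of a fibered predecessor.

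Our main result needs no fibration, and is not confined to knots.

\begin{theorem}\label{main}
A closed oriented 3-manifold with positive first Betti number has only finitely many irreducible predecessors.
\end{theorem}

\begin{corollary}\label{links}
For every knot or link $K\subset S^3$ there are only finitely many $J\leq K$.
\end{corollary}

With \cite{Agol22}, this answers Gordon's question. Let $\vol(Y)$ denote the total volume of the hyperbolic pieces of $Y$. Theorem \ref{main} is the combination of the next two statements, the second of which includes rational homology spheres.

\begin{theorem}\label{volume}
If $b_1(Y)>0$, then the irreducible predecessors of $Y$ have bounded volume.
\end{theorem}

\begin{theorem}\label{bounded}
For every closed oriented 3-manifold $Y$ and every $V$, there are only finitely many $Y'\leq Y$ with $\vol(Y')\leq V$.
\end{theorem}

For Theorem \ref{volume} we show that $\pi_1(Y')$ is approximated by permutation groups of $p$-power order. This lets us compare $L^2$-torsions across $W$. Theorem \ref{bounded} starts, as \cite{Agol22} does, from the theorem of Gerstenhaber and Rothaus. That theorem confines the Chern--Simons invariants of all predecessors, in each fixed dimension, to a finite set. We show that an infinite family of bounded volume violates this in some dimension. The two technical ingredients are proved in the appendices.

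\section{Proof of the main theorems}

For a permutation $\tau$ of a finite set, let $\fix\tau$ be the proportion of points that it fixes. The following is proved in Appendix \ref{appA}.

\begin{theorem}\label{approx}
Let $Y$ be a closed, oriented, irreducible 3-manifold with $b_1(Y)>0$, let $F$ be the fundamental group of its 1-skeleton, and let $p$ be a prime. There are homomorphisms $\sigma_i$ from $F$ to $p$-subgroups $P_i$ of finite symmetric groups, such that $\fix\sigma_i(w)\to1$ if $w$ is trivial in $\pi_1(Y)$, and $\fix\sigma_i(w)\to0$ otherwise.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{volume}]
Let $W$ be a ribbon rational homology cobordism from an irreducible $Y'$ to $Y$. Then $b_1(Y')=b_1(Y)>0$. The group $\pi_1(W)$ is obtained from $\pi_1(Y')$ by adding generators $x_1,\dots,x_k$ and relators $r_1,\dots,r_k$ whose matrix of exponent sums is nonsingular. Choose a prime $p$ not dividing its determinant, and apply Theorem \ref{approx} to $Y'$.

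The equations $r_j=1$ can be solved in $P_i$. Indeed, lifting a solution through a central extension by $\Z/p$ amounts to solving a nonsingular linear system mod $p$. So $\sigma_i$ extends to $F'=F*\langle x_1,\dots,x_k\rangle$ and kills each $r_j$. Pass to a subsequence so that $\fix\sigma_i(w)$ converges for every $w\in F'$. The words with limit $1$ form a normal subgroup; let $\Gamma$ be the quotient. Then $\Gamma$ is a quotient of $\pi_1(W)$ into which $\pi_1(Y')$ injects. Replacing the actions by slowly growing Cartesian powers makes all the other limits $0$. Thus the $\sigma_i$ form a sofic approximation of $\Gamma$, still by $p$-groups.

We use two facts about an integral matrix over a sofic group \cite{ES}. The von Neumann dimension of its kernel is the limit of the normalized nullities in a sofic approximation, and its Fuglede--Kadison determinant is at least $1$.

The chain complex of $(W,Y')$ over $\Z\Gamma$ consists of the Fox matrix $A=(\partial r_j/\partial x_l)$. The augmentation ideal of $\mathbb{F}_p[P_i]$ is nilpotent, so $\sigma_i(A)$ is invertible mod $p$. Hence $(W,Y')$ is $L^2$-acyclic over $\Gamma$. So is $(W,Y)$, whose complex is $A^*$ in degrees $3$ and $2$. The manifold $Y'$ is $L^2$-acyclic with $L^2$-torsion $\rho^{(2)}(Y')=-\vol(Y')/6\pi$ \cite{LS}, \cite[Theorem 4.3]{Luck}, and this is unchanged by induction to $\Gamma$. It follows that $W$ and $Y$ are $L^2$-acyclic over $\Gamma$. Additivity of $L^2$-torsion for the two pairs gives
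\[
\rho^{(2)}(Y')-\log\det A=\rho^{(2)}(W;\Gamma)=\rho^{(2)}(Y;\Gamma)+\log\det A .
\]
If $c_1,c_2,c_3$ are the boundary maps over $\Z\Gamma$ of a fixed triangulation of $Y$, we get
\[
\frac{\vol(Y')}{6\pi}\leq-\rho^{(2)}(Y;\Gamma)=\log\frac{\det c_2}{\det c_1\det c_3}\leq\log\det c_2 .
\]
The size and operator norm of $c_2$ are bounded in terms of the triangulation alone.
\end{proof}

For the next proof we need some terminology. Let $N$ be a compact oriented 3-manifold whose boundary consists of tori. A finite cover of $N$ is {\it $b$-characteristic} if every torus over each $T\subset\partial N$ corresponds to the subgroup $bH_1(T)$. A representation is {\it $b$-regular} on $T$ if its restriction to $T$ is a multiple of the regular representation of $H_1(T;\Z/b)$.

A slope $w$ on $T$ is {\it admissible} if some finite cover $\tilde N$ has a class in $H^1(\tilde N;\Z)$ which vanishes on all curves over $w$ and on all tori over $\partial N-T$, but is nonzero on some torus over $T$.

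Now declare some boundary tori $T_1,\dots,T_k$, $k\geq1$, to be {\it active}. Choose slopes $w_j$ on them, and complete each to a basis $w_j,v_j$ of $H_1(T_j)$. A unitary representation $\alpha$ of $\pi_1(N)$ is {\it $b$-flexible} if the following hold.
\begin{enumerate}
\item It is $b$-regular on the inactive tori.
\item $\alpha(w_j)$ has some finite order $a_j$, and each $a_j$-th root of unity is an eigenvalue of it with multiplicity a positive multiple of $2a_j$. On each of these eigenspaces, $\alpha(v_j)$ has distinct eigenvalues with product $1$.
\item $\alpha$ lies in a smooth family satisfying (1) and (2), for which the eigenvalues of the $\alpha(v_j)$, subject only to these product conditions, are local coordinates.
\end{enumerate}
We call the orientable $I$-bundle over the Klein bottle the {\it Klein piece}. A Seifert manifold is {\it large} if its base orbifold has negative Euler characteristic. Appendix \ref{appB} proves the following.

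\begin{proposition}\label{flex}
Let $N$ have nonempty toral boundary, and be finite volume hyperbolic, large Seifert, or the Klein piece.
\begin{enumerate}
\item[(a)] For all sufficiently divisible $b$, $N$ has a connected regular $b$-characteristic cover of degree at least $2b^2$. If $N$ is not hyperbolic, any $b\geq7$ will do.
\item[(b)] If $N$ is large Seifert, the fiber is admissible on each boundary torus. Otherwise each boundary torus has at least two admissible slopes.
\item[(c)] If $N$ is hyperbolic, with slopes $u_j$ given on the active tori, there are slopes $w_j\neq u_j$ for which $N$ has a $b$-flexible representation for all sufficiently divisible $b$. If $N$ is large Seifert, the same holds with $w_j$ the fiber.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{bounded}]
{\it Step 1: three bounds on predecessors.}
Let $R_n(X)=\mathrm{Hom}(\pi_1(X),U(n))$, and let $W$ be a ribbon rational homology cobordism from $Y'$ to $Y$. Then $R_n(W)\to R_n(Y)$ is injective, and $R_n(W)\to R_n(Y')$ is surjective by \cite{GR}; see \cite[Proposition 2.1]{DLVW}. So if $\pi_1(Y)$ has $r$ generators,
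\begin{equation}\label{dim}
\dim R_n(Y')\leq rn^2 .
\end{equation}

Let $\cs\in\R/\Z$ be the Chern--Simons invariant associated with the class $c_1^2-2c_2$. It agrees on the two ends of a flat cobordism. Its change along a path of connections is the integral of the Chern--Weil form, and a region in which every connection of the path is flat contributes nothing. In particular it is constant on each of the finitely many components of $R_n(Y)$. Hence (compare \cite{DLVW})
\begin{equation}\label{cs}
\cs(R_n(Y'))\text{ lies in a finite set depending only on $Y$ and $n$.}
\end{equation}

Let $\tilde Y\to Y'$ be a cover of degree $d$, and $\chi\in H^1(\tilde Y;\Q/\Z)$. The corresponding flat line bundle has invariant $\pm\lk(\chi,\chi)$, where $\lk(\chi,\chi)=\langle\chi\cup\beta\chi,[\tilde Y]\rangle$ and $\beta$ is the Bockstein. The sum of this bundle and its dual is topologically trivial. Join it to the trivial connection and push the path forward to $Y'$. This shows that $2\lk(\chi,\chi)$ is a difference of two values of $\cs$ on $R_{2d}(Y')$. The linking form is nondegenerate, so
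\begin{equation}\label{tor}
\text{the exponent of }\Tor H_1(\tilde Y)\text{ is bounded in terms of $Y$ and $d$.}
\end{equation}

We will use only these bounds and the bounds on volume and $b_1$. They pass to connected summands. If there are only finitely many possible prime summands, then for some $n$ each has a noncentral representation in $U(n)$, and \eqref{dim} bounds the number of summands. So suppose that $Y_1,Y_2,\dots$ are distinct irreducible manifolds satisfying all the bounds. We pass to subsequences freely, and {\it fixed} means independent of $i$.

Some cases follow at once from \eqref{tor}. A spherical manifold is covered with degree at most $60$ by a lens space or $S^3$. An Anosov torus bundle with trace $t$ has a 2-generated torsion group of order $|t-2|$, and each $t$ occurs for finitely many bundles. A closed Seifert manifold with orientable base, cone orders $p_j$ and Euler number $e\neq0$ has
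\begin{equation}\label{euler}
|\Tor H_1|=|e|\prod p_j .
\end{equation}
Using a double cover if the base is nonorientable, we see that only finitely many $Y_i$ are Seifert fibered over a given orbifold. There are finitely many Euclidean 2-orbifolds. So we may assume that every JSJ piece of $Y_i$ is hyperbolic, large Seifert, or a Klein piece. A piece may be closed.

\smallskip
{\it Step 2: representations of long Dehn fillings.}
Suppose that $N$ has a $b$-flexible representation. Fill its active tori along slopes $s_j=x_jw_j+d_jv_j$, with all $|d_j|$ large. A representation in the family extends over the filling if, on the eigenspace where $w_j$ acts by $\zeta$, every eigenvalue $\lambda$ of $v_j$ satisfies $\lambda^{d_j}=\zeta^{-x_j}$. Move all the eigenvalues but one to the nearest solutions, and determine the last by the product condition. The dimension of the eigenspace is divisible by the order of $\zeta$, so the last is a solution too. Each eigenvalue has moved by $O(1/|d_j|)$. Thus the family contains a representation of the filled manifold, and it tends to $\alpha$ as $\min|d_j|\to\infty$.

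The number of hyperbolic pieces of $Y_i$ is bounded. By the J\o rgensen--Thurston theorem \cite{Thurston}, we may assume that each is obtained from a fixed hyperbolic manifold by filling a fixed, possibly empty, set of cusps along slopes $s_j\to\infty$. Call these cusps active. If the intersection number $\Delta(s_j,u)$ is bounded along a subsequence for some slope $u$, pass to that subsequence and put $u_j=u$. Otherwise choose $u_j$ arbitrarily. In both cases $\Delta(s_j,w)\to\infty$ for every slope $w\neq u_j$. So Proposition \ref{flex}(c) and the previous paragraph apply.

\smallskip
{\it Step 3: the number of pieces is bounded.}
Fix a sufficiently divisible $b$. Extend the JSJ tori of $Y_i$ to a maximal family of disjoint, nonparallel, incompressible tori. Suppose that this family is nonempty and cuts $Y_i$ into $k$ parts, $k_0$ of them hyperbolic. By Step 2 and Proposition \ref{flex}(a), every part has a representation which is $b$-regular on its boundary. On the Seifert parts we use the regular representations of groups of order at least $2b^2$. Take multiples so that all have the same dimension $n$, which may depend on $i$. They then glue to a representation of $\pi_1(Y_i)$.

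The centralizer of each torus has dimension $n^2/b^2$, and that of each Seifert part has dimension at most $n^2/2b^2$. Bending along the $k-1$ tori of a spanning tree of the dual graph gives
\[
\dim R_n(Y_i)\geq\Big(\frac{k-1}{b^2}-\frac{k}{2b^2}-k_0\Big)n^2 .
\]
By \eqref{dim}, $k$ is bounded. So is the number of tori, since $b_1$ is bounded. Hence the number of Seifert pieces, the genera of their bases and their numbers of singular fibers are all bounded.

We may assume that the order of each singular fiber is fixed or tends to infinity. Drill out those of the second kind, and call the new tori active. If $w_j$ is the fiber and $s_j$ is the filling slope, then again $\Delta(s_j,w_j)\to\infty$. We may now assume that every JSJ piece of $Y_i$ is a filling of a fixed manifold along its active tori.

\smallskip
{\it Step 4: there are no active tori.}
Choose a new sufficiently divisible $b$. Step 2 and Proposition \ref{flex} now give a representation of $\pi_1(Y_i)$ of fixed dimension. Suppose that $T_1$ is an active torus of $N$, and put $d=d_1$. In one flexible summand over $N$, take two eigenvalues $e^{2\pi ik_1/d}$ and $e^{2\pi ik_2/d}$ of $v_1$ on the fixed space of $w_1$. For large $i$ we may change $(k_1,k_2)$ to $(k_1+t,k_2-t)$, $t\in[-1,1]$, keeping all other eigenvalues constant. This is a path of flat connections on the complement of one solid torus in $Y_i$, and it extends flatly over that solid torus at $t=-1,0,1$.

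We compute the change in $\cs$ as in \cite{KK}. Only the solid torus contributes, and within it only the two moving line bundles. These have trivial holonomy around $w_1$. So the change is the same as in the lens space whose two meridians are $s_1$ and $w_1$. There the $k$-th character has invariant $qk^2/d$, for some $q$ prime to $d$. Therefore
\[
\cs(1)-2\cs(0)+\cs(-1)=4q/d \pmod 1 .
\]
Since $|d|\to\infty$, this contradicts \eqref{cs}. So the JSJ pieces are fixed, and only the gluing maps vary.

\smallskip
{\it Step 5: the gluing maps are bounded.}
Let $Z$ be a collar of a JSJ torus, or a large Seifert piece. On each boundary torus of $Z$ choose a fixed admissible slope of the piece on the other side. Take a fixed $b$-characteristic cover $\tilde Z$, with orientable base in the Seifert case, and let $\hat Z$ be its filling along the lifted slopes. We claim that $\Tor H_1(\hat Z)$ has bounded exponent if $b$ is sufficiently divisible.

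Let $\tilde T_1,\dots,\tilde T_m$ be the boundary tori of $\tilde Z$. Let $T_l$ be the image of $\tilde T_l$, and let $\gamma_l$ be the core of its filling. For each $l$ choose a cover $\tilde N_l$ of the adjacent piece, with a class $\phi_l$ witnessing admissibility. By Proposition \ref{flex}(a) we may take it to be $b$-characteristic. Let $I_l$ be the set of its tori over $T_l$. Each $\tau\in I_l$ is isomorphic to $\tilde T_l$ as a cover, and $\phi_l$ takes some value $n(\tau)$ on a curve of $\tau$ representing $\gamma_l$.

Let $\chi\in H^1(\hat Z;\Q/\Z)$. For each $(\tau_1,\dots,\tau_m)\in\prod I_l$, take a copy of $\tilde Z$ with the character $n(\tau_1)\cdots n(\tau_m)\chi$. For each $l$ and each $(\tau_j)_{j\neq l}$, take a copy of $\tilde N_l$ with the character $\big(\prod_{j\neq l}n(\tau_j)\big)\chi(\gamma_l)\phi_l$. Glue its torus $\tau_l$ to the $l$-th torus of the copy of $\tilde Z$ indexed by $(\tau_1,\dots,\tau_m)$. The characters match, and they vanish on the unglued tori. Add $b$-characteristic covers of the pieces, with zero character, until the degree is the same over every piece, and glue the remaining tori in pairs.

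We obtain a cover of $Y_i$ of fixed degree with a character $\tilde\chi$. On each copy of $\tilde N_l$, as on the solid tori of $\hat Z$, the character is pulled back from a circle. So these parts contribute nothing to the cup product, and
\[
\lk(\tilde\chi,\tilde\chi)=\Big(\prod_l\sum_{\tau\in I_l}n(\tau)^2\Big)\lk(\chi,\chi).
\]
The coefficient is a fixed positive integer, so the claim follows from \eqref{tor}.

When $Z$ is a collar, $H_1(\hat Z)=\Z/\Delta(w,w')$, where $w,w'$ are the chosen slopes. Thus fixed admissible slopes from the two sides of a JSJ torus have bounded intersection number.

When $Z$ is a large Seifert piece, choose slopes different from its fiber. This is possible by Proposition \ref{flex}(b), since the fibers of adjacent Seifert pieces do not match. The chosen slopes meet the fiber a bounded number of times. By the claim and \eqref{euler}, the Euler number of $\hat Z$ is bounded, and hence so is that of the corresponding filling of $Z$. So after twisting $Z$ along vertical annuli, the chosen slopes lie in a finite set.

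Now every JSJ torus carries two distinct slopes which range over finite sets as seen from either side. If one side is large Seifert, take its fiber and the slope just chosen. Otherwise take two admissible slopes of one side. There are therefore finitely many gluing maps, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{links}]
The theorem follows from Theorems \ref{volume} and \ref{bounded}.

A ribbon concordance restricts to sublinks, so for the corollary it suffices to consider nonsplit $J$ other than the unknot. Fix a one-cusped hyperbolic manifold $M$ with $b_1(M)\geq2$. Glue a copy of $M$ to each boundary torus of the exterior of $J$, by a fixed map in meridian and longitude coordinates. The resulting manifold $Y_J$ is irreducible, and $b_1(Y_J)>0$. Gluing copies of $M\times[0,1]$ to the exterior of the concordance shows that $Y_J\leq Y_K$. So there are finitely many $Y_J$.

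The copies of $M$ are JSJ pieces of $Y_J$, and $M$ has a finite mapping class group. Hence $Y_J$ determines the exterior of $J$ with its meridians, and so $J$ itself, up to finitely many choices.
\end{proof}

\section{Conclusion}

The proof of Corollary \ref{links} uses only the handle structure of the exterior. It applies equally to strongly homotopy-ribbon concordance. It also applies to ribbon rational homology cobordisms between link exteriors in arbitrary 3-manifolds, for predecessors that are irreducible with incompressible boundary.

We have not proved that a rational homology sphere has finitely many predecessors. By Theorem \ref{bounded}, this is equivalent to a bound on their volumes. Theorem \ref{approx} cannot be expected to supply one, since its proof begins with an infinite cyclic cover. The bound in Theorem \ref{volume} depends on a triangulation of $Y$, so it does not settle whether volume is monotone \cite[Question 6.4]{Gordon}. Finally, the proof of Theorem \ref{bounded} is not effective. It would be interesting to bound the crossing number of $J\leq K$ explicitly in terms of that of $K$.

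\appendix

\section{Approximation by finite $p$-groups}\label{appA}

We unwrap loops by repeatedly taking infinite cyclic covers and finite subcomplexes. The method descends from Howie's towers \cite{Howie}, and Lemma \ref{annulus} is an analogue of Higman's theorem on amalgams of $p$-groups over a cyclic subgroup \cite{Higman}. A related linear statement, that locally indicable 3-manifold groups are Lewin groups, is due to S\'anchez-Peralta \cite{SP}.

\subsection{A game}
A {\it junction} in a finite complex $Z$ is a map $j:J\to Z$ from a finite connected complex, together with a subspace $V\subset H^1(J;\Q)$. It is a {\it mark} if $V=H^1(J;\Q)$. A {\it position} is a finite complex, possibly disconnected, with finitely many junctions.

A {\it move} is a map $\theta:Z\to S^1$ such that $[\theta j]\in V$ for every junction. Let $Z^\theta$ be the pullback of $\R\to S^1$. A junction lifts to $Z^\theta$ exactly when $[\theta j]=0$. A {\it reply} is a finite subcomplex of $Z^\theta$, with all the lifts of junctions that it contains.

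The {\it winning} positions form the smallest class that contains the positions without junctions, and contains any position having a move all of whose replies are in the class. They therefore have an ordinal rank, on which we can induct. The following facts are immediate by induction.
\begin{enumerate}
\item[(G1)] If a map $Z'\to Z$ takes junctions to junctions up to homotopy, and $Z$ is winning, then so is $Z'$, with no larger rank. Finite disjoint unions of winning positions are winning. If $Z$ is winning with one set of junctions and also with a set of marks, it is winning with both.
\item[(G2)] Suppose that $Z=Z_0\cup Z_1$, where $Z_0\cap Z_1$ is a forest and $Z_0$ contains all the junctions. If $Z_0$ is winning then so is $Z$, since every move extends.
\item[(G3)] Marks with nontrivial image in a poly-(torsion-free abelian) group form a winning position. So do marks with nontrivial image in a free group, since free groups are residually such groups.
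\end{enumerate}
All attachments below are made using mapping cylinders.

\begin{lemma}\label{leaves}
Let $L=C\cup L_0$ be a position, where $C$ is connected, and either $C\cap L_0$ is a point or $C$ is a circle in $L_0$. Suppose that attaching any finite number of copies of $L$ to a marked circle, by essential maps $C\to S^1$, gives a winning position. If $X$ is winning, then so is any position $Z$ obtained by attaching copies of $L$ along marks $C\to X$ of $X$.
\end{lemma}

\begin{proof}
Induct on the rank of $X$, and let $\theta$ be a move whose replies have smaller rank. Call a copy of $L$ {\it exposed} if $\theta$ is essential on its $C$. Let $Z_0$ be the union of $X$, the mapping cylinders and the unexposed copies. Extend $\theta$ to $Z_0$, null-homotopically on each unexposed copy. Every finite subcomplex of $Z_0^\theta$ lies in a reply for $X$ with copies of $L$ attached. So it is winning by induction.

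Let $\hat Z$ be a marked circle with the exposed copies attached by $\theta$. It is winning by hypothesis, and $\theta$ extends to a map $Z\to\hat Z$. Play on $Z$ by pulling back a winning strategy for $\hat Z$. These moves are legal, since on a lift of a junction $j$ of $Z_0$ they restrict to multiples of $[\theta j]$.

When the game on $\hat Z$ ends, we have a position $Z'$ all of whose junctions lie in the part $Z_0'$ over $Z_0$. No closed lift of the circle is left, so $Z_0'$ lifts to $Z_0^\theta$ and is winning. For the same reason, the rest of $Z'$ meets $Z_0'$ in points and arcs. Apply (G2).
\end{proof}

\begin{lemma}\label{annulus}
If two winning positions $X$ and $A$ are joined by an annulus between marked loops, the result is winning.
\end{lemma}

\begin{proof}
First consider a graph of circles, that is, circles joined by annuli attached with nonzero degrees. Its fundamental group acts affinely on $\Q$, with each circle acting by a nonzero translation. The linear part factors through $H_1$ of the underlying graph. So the circles survive in a group $\Q\rtimes\Z^k$, and marking them gives a winning position by (G3).

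Let $c$ be the marked loop of $A$. By Lemma \ref{leaves}, it suffices to treat a marked circle $z$ with copies $A_1,\dots,A_k$ of $A$ attached by $c=z^{n_i}$, $n_i\neq0$. Let $D$ consist of two circles $c$ and $z$, with $z$ marked, and $k$ annuli identifying $c$ with the $z^{n_i}$. Our position maps to $A\cup_cD$, so by (G1) it suffices to show that $A\cup_cD$ is winning. This follows from Lemma \ref{leaves} with $L=D$, because a circle with copies of $D$ attached is a graph of circles.
\end{proof}

\begin{lemma}\label{junction}
Let $X$ be winning, with marks $C_1,\dots,C_r$ among its junctions. Let $V\subset\bigoplus H^1(C_i;\Q)$ have codimension less than $r$. Attach a cone on $r$ points, one in each $C_i$, and add the junction $(J,V)$, where $J$ is the union of the cone and the $C_i$. The result is winning.
\end{lemma}

\begin{proof}
Suppose first that $X=X_1\sqcup\dots\sqcup X_r$, with $C_i$ in $X_i$. Induct on the number of $X_i$ that are not simply circles with marks. If there are none, each circle gives a nonzero class in $H^1(C_i)$, and some nontrivial combination of these $r$ classes lies in $V$. This move eliminates $J$, and (G1) and (G3) finish the game.

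Otherwise, say that $X_1$ is not such a circle. Let $L=J\cup X_2\cup\dots\cup X_r$ and $C=C_1$. A marked circle with one copy of $L$ attached by an essential map is winning by induction. By Lemma \ref{annulus}, so is a marked circle with several copies attached. Now apply Lemma \ref{leaves} to $X_1$.

In general, use downward induction on the number of components of $X$ that contain some $C_i$. Suppose that $C_1$ shares a component with another $C_i$. Make the move that is constant except on the cone edge to $C_1$, which it wraps once around $S^1$. Every reply lies in a chain of copies $X^0,\dots,X^m$ of $X$, where the $k$-th cone joins $C_1\subset X^{k+1}$ to $C_2,\dots,C_r\subset X^k$. Add the cones in order of decreasing $k$. When it is added, each cone meets more components than the original one did, so the induction applies.
\end{proof}

\subsection{Sutured manifolds}
Fix $Y$ as in Theorem \ref{approx}. From now on all complexes map to $Y$, compatibly with the attaching maps. Call a finite complex {\it resolvable} if marking any finite set of its loops that are essential in $Y$ gives a winning position. By (G1), a finite complex that maps to a resolvable one is resolvable.

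\begin{lemma}\label{edges}
Adding vertices and edges to a resolvable complex $N$ gives a resolvable complex.
\end{lemma}

\begin{proof}
Include the new vertices in $N$. Write a loop $g$, essential in $Y$, as a product of new edges and paths in $N$. Mark every concatenation of a subsequence of these paths which is a loop essential in $Y$. Play until these marks are gone, using (G2). In the resulting complex, collapse each component over $N$ to a point, obtaining a graph.

A closed lift of $g$ is essential in this graph. Indeed, each backtrack $e\,n\,e^{-1}$ that arises in reducing it has $n$ closed. So $n$ is trivial in $Y$, and deleting the backtrack does not change the class of $g$ in $Y$. If all the edges cancelled, we would be left with a closed lift of a mark. Now apply (G3).
\end{proof}

Consider a pair $(B,R)$ of finite complexes, with $B$ connected, such that each of the $r\geq0$ components of $R$ contains a loop essential in $Y$. Call it {\it good} if $N\cup_RB$ is resolvable for every resolvable $N$ and every map $R\to N$.

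\begin{lemma}\label{good}
The pair $(B,R)$ is good if the following two conditions hold.
\begin{enumerate}
\item[(i)] The map $H^1(B;\Q)\to H^1(R;\Q)$ has a nonzero kernel, or its image has codimension less than $r$.
\item[(ii)] For each essential $\theta:B\to S^1$, every finite subcomplex of $B^\theta$ lies in one that is obtained, up to homotopy, from a finite subcomplex of $R^\theta$ by successively attaching vertices, edges and good pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be $N$ with several copies of $B$ attached, and let $\theta:Z\to S^1$. Consider the complexes formed from a finite subcomplex $N'\subset N^\theta$ and the homeomorphic lifts of copies of $B$ that are attached within $N'$. If all of these are resolvable, then by (ii) and Lemma \ref{edges} so is every finite subcomplex of $Z^\theta$, and hence so is $Z$.

If the map in (i) has a nonzero kernel, apply this with $\theta$ constant on $N$ and essential on $B$. Otherwise let $V$ be its image. Replace each copy of $B$ by a cone joining the components of $R$, with a junction $(J,V)$ as in Lemma \ref{junction}. That lemma shows that this position is winning.

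We show by induction on its rank that $Z$ is resolvable. Take a move whose replies have smaller rank. By the definition of $V$, a nonzero multiple $\theta$ of it extends over the copies of $B$. Taking a multiple only replaces the cover by disjoint copies of itself. By injectivity, a copy of $B$ lifts exactly when its junction does. So the complexes of the first paragraph correspond to replies, and they are resolvable by induction.
\end{proof}

Let $S$ be a compact, connected, orientable surface, not a disk or sphere, which is $\pi_1$-injective in $Y$. Then $(S,\partial S)$ is good. Indeed, (i) holds because there is a kernel unless $S$ is planar, and then the codimension is $1<r$. Condition (ii) holds using only vertices and edges.

Call a connected taut sutured manifold $B$ \cite{Gabai} a {\it block} if it has no toral sutures, $R_+(B)\neq\emptyset$, and it is $\pi_1$-injective in $Y$. We use the induction by which sutured hierarchies are constructed \cite[\S\S3--4]{Gabai}, \cite[Theorems 2.6, 4.17 and 4.19]{Scharlemann}. It provides a complexity for taut sutured manifolds, with values in a well-ordered set, and with the following two properties.
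\begin{itemize}
\item Without increasing complexity, one can decompose along product disks until no essential product disk remains.
\item Once that is done, each nonzero class in $H_2(B,\partial B)$ is represented by an incompressible surface $S$ which gives a taut decomposition into pieces of smaller complexity.
\end{itemize}
We take $S$ so that no nonempty union of its components is null-homologous. Then the pieces of a block are blocks, since the frontier of a piece with empty $R_+$ would be such a union.

\begin{lemma}\label{blocks}
If $B$ is a block other than a ball, then $(B,R_-(B))$ is good. Moreover, $Y$ is resolvable.
\end{lemma}

\begin{proof}
By tautness, no component of $R=R_-(B)$ is simply connected. Attaching a ball with one suture, or decomposing $B$ along a product disk, does not change the homotopy type of $N\cup_RB$. So we induct on complexity and assume that $B$ has no essential product disk.

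We have $\chi(B)=\chi(R)$. Since $R_+\neq\emptyset$, the closed components of $R$ are independent in $H_2(B)$. Hence
\[
b_1(R)-b_1(B)=r-1+b_2(R)-b_2(B)<r,
\]
which gives (i).

For (ii), let $S$ be dual to $\theta$ as above, and let $B'$ be the result of decomposing along it. Then $B^\theta$ is a union of copies $B'_k$, $k\in\Z$, with $B'_k$ lying between lifts $S_k$ and $S_{k+1}$ of $S$. Here $R_-(B'_k)=S_k\cup(R^\theta\cap B'_k)$. Start with a large finite part of $R^\theta$ and attach $S_0$. A component of $S_0$ whose whole boundary lies in $R^\theta$ is attached as a good pair. Any other component contributes only vertices and edges, up to homotopy. Then attach $B'_0,\dots,B'_m$ in turn along their $R_-$. Their components are balls, or are good by induction. Translates of these complexes exhaust $B^\theta$, so (ii) holds.

The pair $(Y,\emptyset)$ satisfies (i) because $b_1(Y)>0$. It satisfies (ii) by the same argument, with $S$ a norm-minimizing surface. So $Y$ is resolvable.
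\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Let $Z$ be a winning position whose junctions are marked edge loops, and let $\epsilon>0$. We claim that the 1-skeleton of $Z$ has a finite tower of $\Z/p$-covers with two properties. For each 2-cell, at least a proportion $1-\epsilon$ of the lifts of its boundary are closed. For each mark, at most a proportion $\epsilon$ of its lifts are closed.

Induct on the rank, and let $\theta$ be a move whose replies have smaller rank. For large $m=p^k$, the marks on which $\theta$ is essential have no closed lifts to $Z_m=Z^\theta/m\Z$. There is a reply $Z'$ which embeds in $Z_m$ and contains all but a bounded number of the lifts of each cell and of each remaining mark, the bound being independent of $m$. Apply the induction to $Z'$ with $\epsilon/2$. A $\Z/p$-cover of a subgraph extends to the whole graph, so the resulting tower extends over the 1-skeleton of $Z_m$. This proves the claim.

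The monodromy group of such a tower is a $p$-group. By Lemma \ref{blocks} we may apply the claim to $Y$, with more and more essential loops marked and with $\epsilon\to0$.
\end{proof}

\section{A lemma on eigenvalues}\label{appB}

A collection of subgroups $E_j$ is {\it almost malnormal} if $E_i\cap gE_jg^{-1}$ is finite unless $i=j$ and $g\in E_j$. The following is a relative of Borel's theorem that word maps are dominant \cite{Borel}, for several words at once.

\begin{lemma}\label{eigen}
Let $G$ be finitely generated and virtually free. Let $E_j=W_j\times\langle v_j\rangle$, $1\leq j\leq k$, be an almost malnormal collection, where $W_j=\langle w_j\rangle$ has finite order $a_j$ and $v_j$ has infinite order. Then $G$ has a unitary representation satisfying conditions (2) and (3) in the definition of flexibility, with (1) replaced by the condition that every finite subgroup acts by a multiple of its regular representation.
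\end{lemma}

\begin{proof}
Let $G$ act cocompactly and without inversions on a tree $\mathcal T$, with finite stabilizers. A {\it line of type $j$} is a translate of the oriented axis of $v_j$. By almost malnormality, the stabilizer $E_L$ of a line $L$ is the corresponding conjugate of $E_j$, and lines of different types are distinct. Let $W_L$ be the torsion subgroup of $E_L$. It fixes $L$ pointwise.

\smallskip
{\it Relations.} The space $\mathrm{Hom}(G,U(n))$ is a manifold. Suppose that a representation $\alpha$ is a multiple of the regular representation on finite subgroups, and is multiplicity free on each $E_j$. Near $\alpha$, the arguments of the eigenvalues of the $v_j$ define a smooth map. Its differential is given by restriction from $H^1(G;\mathfrak u(n))$ to $\bigoplus H^1(E_j;\mathfrak u(n))$. Dualizing and computing $H_1$ on $\mathcal T$, we see that the cokernel is dual to the space of {\it relations}. These are the equivariant families of skew-Hermitian operators $f_L\in\alpha(\C[E_L])$ such that
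\begin{equation}\label{relation}
\sum_{L\ni e}\pm f_L=0\quad\text{for every edge $e$ of $\mathcal T$},
\end{equation}
where the signs compare the orientations of $L$ and $e$.

Call a relation {\it trivial} if $f_L\in\alpha(\C[W_L])$ for all $L$. Then \eqref{relation} is an identity in the group algebra of the stabilizer of $e$, so it holds for every representation. It says that a certain linear combination of the arguments of the determinants in (2) is locally constant. If every relation at $\alpha$ is trivial, the eigenvalue map is therefore a submersion to an affine space containing all variations that preserve those determinants. A local section then gives (3). So it suffices to find $\alpha$ satisfying (2) with only trivial relations.

\smallskip
{\it A finite graph.} A finite right $G$-set $\Omega$ on which finite subgroups act freely gives a graph $\Omega\times_G\mathcal T$. The lines project to immersed {\it cycles}, and the cycles of type $j$ correspond to the orbits of $E_j$. By subgroup separability we can start with a connected graph in which all cycles are embedded. Pass to its mod $2$ homology cover $\mathcal G_0$.

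Any two cycles of $\mathcal G_0$ have empty or connected intersection. Indeed, paths along them with the same endpoints project to the same mod $2$ chain. This chain is then an arc, possibly constant, in both projected cycles, and its lift joins the endpoints.

Distinct embedded cycles are pairwise linearly independent in homology. So for a large prime $q$ there is a homomorphism $H_1(\mathcal G_0)\to(\Z/q)^2$ under which they stay pairwise independent. Let $\mathcal G_1$ be the corresponding cover. Its cycles are embedded and have length at least $q$. Any two that meet do so in an arc whose length is bounded independently of $q$.

Take $2a_1\cdots a_k$ disjoint copies of $\mathcal G_1$. A {\it class} is the set of lifts, in one copy, of one cycle of $\mathcal G_0$. Given edges $(x,e)$ and $(x',e)$ in different copies, we may {\it switch} them, that is, cut both and reconnect them crosswise, matching $xh$ with $x'h$ for $h$ in the stabilizer of $e$. This gives a new $G$-set, in which each cycle through the first edge is spliced to one through the second.

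For every two classes of the same type in different copies, make a switch which splices a cycle of one to a cycle of the other. Then make a second switch over the same two edges of $\mathcal G_0$, with the same matching. The number of switches is independent of $q$. So for large $q$ we can place them with no cycle through two switched edges. Call the result $\mathcal G$, with $G$-set $\Omega$. It has two properties.
\begin{enumerate}
\item[(A)] Every cycle $C$ has an edge such that each other cycle through that edge meets $C$ in a connected set.
\item[(B)] Suppose that each cycle $C$ of type $j$ is given a coefficient $c(C)\in\C[W_j]$, and that the signed sum at every edge vanishes in the group algebra of the edge stabilizer. Then $c(C)$ depends only on the type of $C$.
\end{enumerate}

For (A), take any edge of $C$ lying on no other spliced cycle. One exists when $q$ is large.

For (B), the coefficients satisfy the same equations in each copy of $\mathcal G_1$. Over an edge of $\mathcal G_0$, these equations say that a sum of functions on $(\Z/q)^2$ vanishes, where the summands are invariant under pairwise distinct subgroups of order $q$. By Fourier transform, each summand is constant. So $c$ is constant on classes, and the switches make it constant on types.

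\smallskip
{\it The representation.} Consider first the permutation representation on $\Omega$. Before switching, the number of copies ensures that the eigenspaces of $w_j$ have dimensions divisible by $2a_j$, and that $v_j$ has determinant $1$ on each. A splice of two cycles of type $j$ changes the signs of these determinants, and splices come in pairs. So the determinants are still $1$.

Let $\alpha$ be this representation twisted by $e^{it}$, where $t\in H^1(\mathcal G;\R)$ is generic subject to $\sum t(C)=0$ over the cycles of each type. The determinants are unchanged. Let $\ell_C$ be the number of $W_j$-orbits in the $E_j$-orbit of a cycle $C$. In each eigenspace of $w_j$, this cycle contributes $\ell_C$ distinct eigenvalues, and the twist rotates them by $t(C)/\ell_C$. By (B), the difference $t(C)/\ell_C-t(C')/\ell_{C'}$ does not vanish identically for distinct cycles of the same type. So $\alpha$ satisfies (2).

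Finally, let $(f_L)$ be a relation. Let $(x,e)$ be an edge as in (A), on the cycle of the orbit $xE_L$, with $e\subset L$. For another line $L'\ni e$, suppose that $xg=xg'$ with $g\in E_L$ and $g'\in E_{L'}$. By (A), we may change $g$ and $g'$ by elements of $E_L$ and $E_{L'}$ fixing $x$, so that $ge=g'e$. Edge stabilizers act freely, so then $g=g'\in E_L\cap E_{L'}\subset W_L$. Thus $xE_L\cap xE_{L'}\subset xW_L$.

It follows that, for $y\in xE_L-xW_L$, only $f_L$ contributes to the $(x,y)$ entry of \eqref{relation}. So this entry of $f_L$ is zero, and $f_L$ acts on the orbit by an element $c(C)\in\C[W_L]$. These elements satisfy the hypothesis of (B). Hence the relation is trivial.
\end{proof}

To apply this to hyperbolic manifolds we use group-theoretic Dehn filling. Let $\Gamma$ be hyperbolic relative to $\mathcal P$. This holds, for example, if $\Gamma$ is hyperbolic and $\mathcal P$ is a finite almost malnormal collection of quasiconvex subgroups. A {\it filling} is the quotient of $\Gamma$ by the normal closure of subgroups $K_P\lhd P\in\mathcal P$. It is {\it long} if the $K_P$ avoid a suitable finite set of nontrivial elements. It is {\it deep} if the $K_P$ have finite index and lie in suitable finite index subgroups.
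\begin{enumerate}
\item[(F1)] The groups $P/K_P$ embed in a long filling, which is hyperbolic relative to them. In particular they form an almost malnormal collection. The quotient map is injective on any prescribed finite set \cite{Osin,GM08}.
\item[(F2)] A relatively quasiconvex subgroup $H$ has relatively quasiconvex image in a long, $H$-wide filling \cite{GM21}. Wide means that $DK_P$ avoids a suitable finite subset of $P-D$, for each of the finitely many classes of infinite intersections $D=P\cap gHg^{-1}$. If the $D$ are separable, deep fillings are wide.
\item[(F3)] Let $\Gamma$ be hyperbolic and virtually special, or a lattice in $PSL_2(\C)$ with its cusp subgroups. Then deep fillings of $\Gamma$ are hyperbolic and virtually special. Quasiconvex subgroups in the first case, and finitely generated subgroups in the second, are separable \cite{Wise,AGM,Agol13}.
\item[(F4)] Let $H$ be an infinite quasiconvex subgroup of a virtually special hyperbolic group. There is a finite almost malnormal collection $\mathcal P$ of quasiconvex subgroups, each virtually conjugate into $H$, such that in deep fillings along $\mathcal P$ the image of $H$ is quasiconvex of strictly smaller height \cite[Appendix]{Agol13}. Height is a nonnegative integer, which is zero only for finite subgroups.
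\end{enumerate}

\begin{proof}[Proof of Proposition \ref{flex}]
Suppose first that $N$ is Seifert fibered with fiber $h$, and let $b\geq7$. Kill $bH_1(T)$ for every boundary torus $T$. For the Klein piece the quotient has order $2b^2$. For large $N$ it is an extension of a cocompact hyperbolic 2-orbifold group by $\langle h\rangle=\Z/b$, so it is infinite and residually finite. In both cases the groups $H_1(T;\Z/b)$ embed. This proves (a).

If $N$ is large, some finite cover of its base has two boundary circles over the one given by $T$. The class dual to an arc joining them shows that $h$ is admissible. For the Klein piece, the double cover $T^2\times I$ shows that the fibers of both Seifert fibrations are admissible. This proves (b).

For (c), kill $h^b$, and kill $bH_1(T)$ only for the inactive tori. The quotient is an extension by $\Z/b$ of the group of a hyperbolic 2-orbifold with nonempty boundary. So it is virtually free, and the images of the active tori form an almost malnormal collection. Apply Lemma \ref{eigen}.

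\smallskip
Now let $N$ be hyperbolic and $G=\pi_1(N)$. Part (a) follows from (F1) and (F3).

Consider representations to $SL_2(\C)$ for which the inactive cusps are parabolic and the squared traces of the $u_j$ are all equal. By Thurston's Dehn surgery theorem \cite{Thurston}, their characters include a curve through the discrete faithful one, on which these traces are nonconstant. At a pole of the traces, the Culler--Shalen construction \cite{CS} gives an essential surface $\Sigma$, disjoint from the inactive tori, such that every $u_j$ acts hyperbolically on the dual tree. Thus $\Sigma$ meets $T_j$, in a slope $w_j\neq u_j$.

Let $\mathcal H$ be the set of vertex groups of this splitting. None of them is a virtual fiber. Otherwise it would contain a nontrivial normal subgroup of $G$ that is elliptic on the Bruhat--Tits tree. That subgroup would fix the axes of all conjugates of $u_1$ pointwise. This is impossible, because the tautological representation is faithful and nonelementary. So the groups in $\mathcal H$ are geometrically finite, and hence relatively quasiconvex \cite{AFW}.

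The edge groups are separable. So there is a finite index normal subgroup $G'\lhd G$ such that no element of $G'$ fixing a vertex on the axis of $v_j$ takes one of the two adjacent edges of the axis to the other. Killing all $G'\cap H$, $H\in\mathcal H$, gives the fundamental group $G_0$ of a graph of finite groups. In it, $w_j$ and the inactive tori have finite image, and $v_j$ has infinite order. Some free subgroup of finite index in $G_0$ has a homomorphism to $\Z$ that is nonzero on a power of $v_j$. Hence $w_j$ is admissible. Since $u_j$ was arbitrary, this proves (b).

For (c), we must replace $G_0$ by a quotient in which the active tori are almost malnormal. Choose a large, sufficiently divisible $a$, and kill the $w_j^a$. The quotient is the group of a finite volume hyperbolic orbifold. Then kill $bH_1(T)$ for the inactive tori, where $b$ is sufficiently divisible. Both fillings are long, and wide for $\mathcal H$. For the first, this holds because conjugates of $H\in\mathcal H$ meet $\pi_1(T_j)$ inside $\langle w_j\rangle$. By (F1)--(F3), we obtain a quotient $\Gamma$ of $G$ with the following properties.
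\begin{itemize}
\item $\Gamma$ is hyperbolic and virtually special, and $G\to G_0$ factors through it.
\item The groups $E_j=\pi_1(T_j)/\langle w_j^a\rangle$ embed as an almost malnormal collection, and each inactive torus has image $H_1(T;\Z/b)$.
\item The groups in $\mathcal H$ have quasiconvex images.
\end{itemize}

Suppose that some $H\in\mathcal H$ has infinite image, and take $\mathcal P$ as in (F4). Its members have finite image in $G_0$, while $v_j$ does not. So $\mathcal P\cup\{E_j\}$ is almost malnormal. A deep filling along $\mathcal P$ is also a long filling along $\mathcal P\cup\{E_j\}$, with trivial kernels in the $E_j$. By (F1)--(F4), such a filling preserves the three properties and lowers the height of the image of $H$. Treating the members of $\mathcal H$ one at a time, we reach a $\Gamma$ in which they all have finite image.

Let $\bar G$ be the fundamental group of the graph of groups formed by the images in $\Gamma$ of the vertex and edge groups. It is virtually free. We have surjections $G\to\bar G\to\Gamma$, and the second has torsion-free kernel. The boundary tori have the same images in $\bar G$ as in $\Gamma$.

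If $E_i\cap gE_jg^{-1}$ is infinite in $\bar G$, then malnormality in $\Gamma$ gives $i=j$, and we may multiply $g$ by an element of $E_j$ so that it dies in $\Gamma$. It preserves the axis of $E_j$, so it has a power in $E_j$. That power is trivial, and hence $g=1$. So the $E_j$ are almost malnormal in $\bar G$, and Lemma \ref{eigen} proves (c).
\end{proof}

\end{document}
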